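\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\kk}{\langle k\rangle}
\newcommand{\bL}{\mathbf L}
\newcommand{\bK}{\mathbf K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Stability of the black brane]{Nonlinear stability of the anti-de Sitter black brane and its relaxation as a conformal viscous fluid}
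\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the return to equilibrium of the strongly coupled conformal plasma, whose microscopic description is the five-dimensional anti-de Sitter black brane. We prove that, over any flat three-torus and with reflecting boundary conditions, the black brane is nonlinearly asymptotically stable under analytic perturbations of zero total momentum. No symmetry is assumed. On large tori, the relaxation of sufficiently small long-wavelength perturbations is described for all time by first-order causal viscous hydrodynamics with $\eta/s=1/4\pi$.

\bigskip
\noindent\textbf{Keywords:} relativistic viscous fluids; conformal symmetry; black branes; nonlinear stability.

\bigskip
\noindent\textbf{Mathematics Subject Classification (2020):} Primary: 35Q76; Secondary: 35Q75, 83C57, 35B35.
\end{abstract}

\maketitle
\tableofcontents

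\section{Introduction}

Conformal viscous hydrodynamics is meant to describe how a hot relativistic plasma returns to equilibrium. At strong coupling, both its equations and the value of its viscosity are extracted from a microscopic model, namely Einstein's equations near an anti-de Sitter (AdS) black brane \cite{PSS,BRSSS,BHMR}. This paper shows that the microscopic model does return to equilibrium, and that the viscous fluid describes the process.

Let $\T=\R^3/\Gamma$ be a flat torus and let $g$ be the Minkowski metric on $\R\times\T$. We consider the equations
\begin{equation}\label{E}
\Ric(G)=-4G
\end{equation}
for five-dimensional metrics in Bondi form,
\begin{equation}\label{Bondi}
G=z^{-2}\big[-2N\,dt\,dz-2aN\,dt^2+h_{ij}(dx^i+b^idt)(dx^j+b^jdt)\big],\qquad \det h=1,
\end{equation}
where $x\in\T$ and $z>0$. Greek indices refer to $(t,x)$ and Latin indices to $x$. We impose the reflecting boundary condition, which fixes the conformal boundary $\{z=0\}$ to be $(\R\times\T,g)$:
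\begin{equation}\label{BC}
z^2G=G_0+z^4B,\qquad G_0=-dt^2-2\,dt\,dz+dx^2,
\end{equation}
with $B$ smooth up to $z=0$. In suitable units the energy-momentum tensor of the plasma is \cite{dHSS}
\[
T=4B-(\tr_gB)\,g,
\]
where $B$ is pulled back to $\{z=0\}$. The black brane is the solution
\[
\bar G=z^{-2}\big[-f\,dt^2-2\,dt\,dz+dx^2\big],\qquad f=1-z^4 .
\]
Its horizon is $\{z=1\}$, and $\bar B=dt^2$, $\bar T=\operatorname{diag}(3,1,1,1)$.

Write $h=\exp\varphi$, with $\varphi$ symmetric and trace-free, and set
\[
q^\mu=T^{0\mu}-\bar T^{0\mu},\qquad p=z^{-3}\partial_z\varphi .
\]
The initial data are the values of $q(x)$ and $p(x,z)$ on the ingoing null hypersurface $\{t=0\}$. They are subject to no constraint equations. We first state the results, and then turn to earlier work and to the hypotheses.

\begin{theorem}\label{T1}
Let $\T$ be any flat three-torus and let $R>0$. There are $\delta_0,c>0$ with the following property. Let $q_{(0)}$ and $p_{(0)}$ be real data that extend holomorphically to
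\[
|\im x|<2R,\qquad \dist(z,[0,1])<R,
\]
and are bounded there by $\delta\le\delta_0$. Assume that $\int_\T q_{(0)}\,dx=0$.

Then there is a smooth solution $G$ of \eqref{E}--\eqref{BC} with these data on
\[
\mathcal M=\{t\ge0,\ x\in\T,\ 0<z\le z_*(t)\},\qquad z_*(t)=1+c(1+t)^{-5}.
\]
For every $n\ge0$ it satisfies, on $\mathcal M$,
\begin{equation}\label{decay}
|\partial_{t,x,z}^n(B-\bar B)|\le C_n\,\delta\,e^{-ct^{1/4}} .
\end{equation}
The inner boundary $\{z=z_*(t)\}$ is spacelike and foliated by trapped tori.
\end{theorem}

Thus the solution has a complete conformal infinity and contains a black hole. Its exterior, including the horizon, converges to that of the black brane, and $T\to\bar T$.

The fluid with which we compare $T$ is the first-order causal conformal fluid of Bemfica, Disconzi and Noronha \cite{BDN},
\begin{equation}\label{fluid}
\mathcal T_{\alpha\beta}=(3\theta^4+A)\big(u_\alpha u_\beta+\tfrac13\Pi_{\alpha\beta}\big)-\eta\sigma_{\alpha\beta}+u_\alpha Q_\beta+u_\beta Q_\alpha,\qquad \partial^\alpha\mathcal T_{\alpha\beta}=0 .
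\end{equation}
Here $u$ is the four-velocity, $\Pi=g+u\otimes u$, $\theta$ is $\pi$ times the temperature, and
\begin{gather*}
A=a_1\eta\,(3u^\mu\partial_\mu\log\theta+\partial_\mu u^\mu),\qquad
Q_\alpha=a_2\eta\,(\Pi_\alpha^\mu\partial_\mu\log\theta+u^\mu\partial_\mu u_\alpha),\\
\sigma_{\alpha\beta}=\Pi^\mu_\alpha\partial_\mu u_\beta+\Pi^\mu_\beta\partial_\mu u_\alpha-\tfrac23\Pi_{\alpha\beta}\partial_\mu u^\mu .
\end{gather*}
We take $\eta=\theta^3$, which is the value $\eta/s=1/4\pi$. The constants $a_1,a_2>0$ are arbitrary, so the causal range $a_1>4$, $a_2\ge3a_1/(a_1-1)$ is included. Dots will denote linearizations of the fluid variables at $\theta=1$, $u=\partial_t$.

\begin{theorem}\label{T2}
Let $\mathfrak q$ be an $\R^4$-valued trigonometric polynomial of mean zero, and let $\T=(\R/2\pi L\mathbb Z)^3$. Let $G$ be the solution with data $q_{(0)}=\delta\mathfrak q(x/L)$, $p_{(0)}=0$. Let $\dot{\mathcal T}$ come from the solution of the linearization of \eqref{fluid} with $(12\dot\theta,4\dot u^i)=\dot{\mathcal T}^{0\mu}=\mathfrak q(x/L)$ at $t=0$. There is a constant $C$, independent of $L$, such that for all large $L$ and all $0<\delta\le\delta(L)$,
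\[
\sup_{t\ge0,\ x\in\T}|T-\bar T-\delta\dot{\mathcal T}|\le C\delta/L .
\]
\end{theorem}

The perturbation has size $\delta$ and is damped at times of order $L^2$. On that scale viscosity is a leading-order effect, and the error would be of order $\delta$ with any other value of $\eta$.

For the fluid \eqref{fluid}, local well-posedness in Sobolev spaces is due to Bemfica, Disconzi, Rodriguez and Shao \cite{BDRS}, and global stability of equilibrium to Sroczinski \cite{Sr}. Its derivation from the black brane by a formal expansion is in \cite{BHMR,HK}.

On the gravitational side, local existence with reflecting boundary conditions goes back to Friedrich \cite{Fr}; see \cite{EK} for higher dimensions. Nonlinear stability has been proved for the Einstein--Klein--Gordon system under spherical symmetry \cite{HS1} and under toroidal symmetry \cite{DW2}. Without symmetry, spherical AdS black holes are linearly stable \cite{GH}. However, waves on them decay only logarithmically \cite{HS2}, and nonlinear models show weak turbulence \cite{KM}. Flat horizons also carry modes whose lifetime grows with the frequency, but only polynomially \cite{FL}, and scalar waves decay with a loss of derivatives \cite{DW1}. To our knowledge, Theorem \ref{T1} is the first nonlinear stability result for the black brane outside a symmetry class.

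We use the null formulation familiar from numerical holography \cite{CY}. It is only weakly hyperbolic \cite{GBHPZ}, and we work with functions holomorphic in $x$ and $z$. The main step is a linear estimate with a parameter $\ep$. If the radius of analyticity is allowed to decrease at rate $\ep$, then solutions decay at rate $\ep^{7/10}$. Moreover, the solution operator recovers the derivative lost by the nonlinearity, at the cost of only a power of $1/\ep$. We then let $\ep$ decrease with time, so that $\int\ep\,dt$ is finite while $\int\ep^{7/10}dt$ grows like a power of $t$. Shrinking radii are the classical device of the Cauchy--Kovalevskaya theorem \cite{Ni}. The principle that weak hyperbolicity permits an arbitrarily slow loss is that of Bony and Schapira \cite{BS}.

The condition on the mean of $q^0_{(0)}$ only fixes the final temperature. It can be arranged by a dilation, since our constants are locally uniform in $\Gamma$. The vanishing of the total momentum is a true restriction, of codimension three: we do not treat boosted final states. Analyticity is essential to our proof, and the corresponding statement in Sobolev spaces is not proved here. Since $\delta_0$ depends on the torus, Theorem \ref{T2} sees only the linearized fluid. We do not claim that the exponent $1/4$ is optimal.

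\section{A reduced system of equations}\label{S2}

In this section we reduce \eqref{E} to an evolution equation for $(q,p)$. Put $r=1/z$ and $\fh=r^2h$. The vector fields
\[
n=\partial_r,\qquad \bar n=\partial_t-b^i\partial_i+r^2a\,\partial_r
\]
are null and orthogonal to the tori, and $G(n,\bar n)=N$. The second fundamental forms and the torsion of the tori are
\[
K=\tfrac12\fh^{-1}\partial_r\fh,\qquad J=\tfrac12\fh^{-1}(\partial_t\fh-\mathcal L_b\fh+r^2a\,\partial_r\fh),\qquad
\omega_i=\frac{\partial_iN+\fh_{ij}\partial_rb^j}{2N}.
\]
Let $\nabla$ be the connection of the tori. The structure equations of the null hypersurfaces $\{t=\mathrm{const}\}$ (compare \cite{MW,CY}) read
\begin{align*}
\Ric_{rr}&=-\partial_r\tr K-\tr K^2+\tr K\,\partial_r\log N,\\
\Ric_{ri}&=(\partial_r+\tr K)\omega_i-\partial_r\partial_i\log N+\nabla_jK^j_i-\partial_i\tr K,\\
\fh^{-1}(\Ric_{ij})&=\fh^{-1}\big(\Ric(\fh)_{ij}-2\nabla_{(i}\omega_{j)}-2\omega_i\omega_j\big)\\
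&\quad-N^{-1}\big(2\partial_rJ+2[K,J]+(\tr K)J+(\tr J)K\big).
\end{align*}
A hat denotes the trace-free part. Introduce
\begin{gather*}
\Theta=z\partial_z,\qquad P=\tfrac12h^{-1}\Theta h,\qquad \zeta=z\omega,\qquad zJ=jI+M\quad(\tr M=0),\\
\cR=h^{-1}\big(z^2\Ric(h)_{il}-2z\nabla_{(i}\zeta_{l)}-2\zeta_i\zeta_l\big).
\end{gather*}
Then $K=z(I-P)$. The components $rr$, $ri$, $ij$ of \eqref{E} and the definition of $\omega$ become
\begin{subequations}\label{R}
\begin{align}
\Theta\log N&=-\tfrac13\tr P^2,\label{R1}\\
(\Theta-4)\zeta_i&=-z\big(\tfrac13\partial_i\tr P^2+\nabla_lP^l_i\big),\label{R2}\\
\Theta b^i&=-h^{il}(2N\zeta_l-z\partial_lN),\label{R3}\\
2(\Theta-4)j&=-N\big(4+\tfrac13\tr\cR\big),\label{R4}\\
(2\Theta-5)M+2[P,M]&=-3jP-N\widehat\cR .\label{R5}
\end{align}
\end{subequations}
The definition of $J$ is equivalent to
\begin{equation}\label{R6}
a=j+\tfrac13z\,\partial_ib^i,\qquad
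z\partial_th=a\Theta h+2hM+z\big(\mathcal L_bh-\tfrac23(\partial_ib^i)h\big).
\end{equation}

Given $(q,p)$, we solve \eqref{R} successively from $z=0$. We require that $\varphi$, $N-1$, $b$ and $M$ be $O(z^4)$, and that
\begin{equation}\label{norm}
\zeta_i=\tfrac12q^iz^4+O(z^5),\qquad j=\tfrac12-\tfrac12\big(1+\tfrac13q^0\big)z^4+O(z^5).
\end{equation}
The solution is unique and is built from the operators
\[
(\Theta+s)^{-1}F(z)=\int_0^1\tau^{s-1}F(\tau z)\,d\tau,\qquad s>0 .
\]
For instance, $\varphi=z^4(\Theta+4)^{-1}p$. The antisymmetric part of $hM$ and the trace of $M$ solve homogeneous equations, so they vanish. Reading off $B$, we find
\[
T^{00}=3+q^0,\qquad T^{0i}=q^i,\qquad T^{ij}=\big(1+\tfrac13q^0\big)\delta^{ij}+p_{ij}|_{z=0}.
\]
Define the symmetric trace-free matrix $v$ by
\[
z^4v=(d\exp_\varphi)^{-1}\big[2hM+z\big(\mathcal L_bh-\tfrac23(\partial_ib^i)h\big)\big].
\]
Then the second equation in \eqref{R6} reads $\partial_t\varphi=z^3(ap+v)$. At $z=0$, equation \eqref{R5} gives $z^{-4}M=-p/4$. Hence
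\begin{equation}\label{cancel}
(ap+v)|_{z=0}=0 .
\end{equation}
The reduced system for $U=(q,p)$ is
\begin{equation}\label{red}
\begin{gathered}
\partial_tq^0+\partial_iq^i=0,\qquad \partial_tq^i+\tfrac13\partial_iq^0+\partial_lp_{il}|_{z=0}=0,\\
\partial_tp=\mathcal F(q,p):=(\partial_z+3/z)(ap+v).
\end{gathered}
\end{equation}
The first line says that $\partial^\nu T_{\nu\mu}=0$. The black brane is $U=0$.

\begin{proposition}\label{P:E}
A smooth solution of \eqref{red} determines a solution of \eqref{E}--\eqref{BC}.
\end{proposition}

\begin{proof}
Let $\mathsf E=\Ric(G)+4G$ and $\mathsf S=\mathsf E-\frac12(\tr\mathsf E)G$. By construction $\mathsf E_{rr}=\mathsf E_{ri}=\mathsf E_{ij}=0$. Therefore
\[
\mathsf S(n,\cdot)=0,\qquad \mathsf S_{ij}=-N^{-1}\mathsf E(n,\bar n)\fh_{ij}.
\]
The Bianchi identity is
\[
(Nr^3)^{-1}\partial_C(Nr^3\mathsf S^C_D)+\tfrac12\mathsf S_{CC'}\partial_DG^{CC'}=0 .
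\]
For $D=r$ it gives $\mathsf E(n,\bar n)=0$. For $D=i$ it then gives $\partial_r(r^3\mathsf E_{ti})=0$. Once $\mathsf E_{ti}=0$, the case $D=t$ gives $\partial_r(r^3\mathsf E_{tt})=0$. It is thus enough to prove $\mathsf E_{t\mu}=O(z^4)$.

Use the coordinates $(x^0,x^i,z)$ with $x^0=t+z$, in which $G_0=dz^2+g$. In terms of the connection of $\tilde G=z^2G$,
\[
\mathsf E=\Ric(\tilde G)+3z^{-1}\tilde\nabla^2z+\big(z^{-1}\tilde\Box z-4z^{-2}(|dz|^2_{\tilde G}-1)\big)\tilde G .
\]
Substituting $\tilde G=G_0+z^4B$, we get
\[
\mathsf E_{z\mu}=z^3\big(2\partial^\nu B_{\nu\mu}-2\partial_\mu\tr_gB-\tfrac32\partial_\mu B_{zz}\big)+O(z^4).
\]
At $z=0$ we have $B_{zz}=B_{00}=-\tr_gB$, because $N=1+O(z^8)$ and $\tr\varphi=0$. So the bracket equals $\frac12\partial^\nu T_{\nu\mu}=0$ there. The new coordinate field $\partial_z$ is $\partial_z-\partial_t$ in the old coordinates. Since $\mathsf E(n,\cdot)=0$, the claim follows.
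\end{proof}

\section{Decoupling}\label{S3}

Here we reduce the linearization $\partial_tU=\bL U$ of \eqref{red} at $U=0$ to scalar equations. Our variables are versions, in Bondi gauge and with sources, of the master functions of Kodama and Ishibashi \cite{KI}.

In this section all fields are linearized, and a prime denotes $\partial_z$. The perturbation of $N$ vanishes. Write the perturbation of $j$ as $-\frac12mz^4$, and let $y=z^{-4}\Theta b=-2z^{-4}\zeta$. With $\partial y$ the symmetrized gradient, \eqref{R} and \eqref{red} give
\begin{equation}\label{Lp}
(\bL U)_p=\tfrac12(fp)'+\frac3z\big(z^{-4}M+\tfrac14fp\big)-z^{-5}\widehat\cR+2\widehat{\partial y},\qquad
(2\Theta-5)M=-\tfrac34z^4fp-\widehat\cR .
\end{equation}

Let $\bL_\xi$ be the action of $\bL$ on the mode $e^{i\xi\cdot x}$, and put $k=|\xi|$. After a rotation, $\xi=(k,0,0)$. The system splits into the following sectors, which we label by an integer $\nu$ and two constants:
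\[
\begin{array}{c|c|c|c}
\nu&\text{component of }\varphi,\ p&\text{other unknowns}&(\mathsf c,\mathsf e)\\\hline
5&23\ \text{ or }\ 22-33&\text{none}&(0,1)\\
3&1l,\ l=2,3&b^l,\ y_l,\ q^l&(1,0)\\
1&11&b^1,\ y_1,\ q^1,\ m,\ q^0&(\frac43,-\frac13)
\end{array}
\]
We drop the indices within a sector. In each sector $2\widehat{\partial b}=\mathsf c\,ikb$, and the trace-free linearized Ricci tensor of $h$ is $\frac12\mathsf e k^2\varphi$. For $\xi=0$ we always assume $q=0$ and treat all five components as belonging to $\nu=5$.

Consider the equation
\begin{equation}\label{res}
(\lambda-\bL_\xi)U=(0,F),
\end{equation}
and put
\[
F_0=(2\Theta+5)(\Theta+4)^{-1}F,\qquad F_1=\int_0^zF_0,\qquad F_2=\int_0^zF_1,\qquad E=\lambda\varphi-\mathsf c\,ikb .
\]
The radial equations give
\begin{equation}\label{rad}
\varphi'=z^3p,\qquad b'=z^3y,\qquad y'=ikp,\qquad m'=\tfrac13(iky-k^2z^{-3}\varphi).
\end{equation}
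The boundary values are $y(0)=-q^l$ or $-q^1$, and $m(0)=q^0/3$. The equation for $\varphi$ is
\[
zE=\tfrac12f\Theta\varphi+2M+z^5(\Theta+4)^{-1}F .
\]
Applying $2\Theta-5$ to eliminate $M$, we obtain
\begin{equation}\label{E0}
(fp)'-2\lambda p+\mathsf c\,iky+3z^{-4}E-\mathsf e k^2z^{-3}\varphi+F_0=0 .
\end{equation}
The conservation laws are conditions at $z=0$:
\begin{equation}\label{cons}
\lambda y=ikp\quad(\nu=3),\qquad\qquad \lambda y=ik(p+m),\quad 3\lambda m=iky\quad(\nu=1).
\end{equation}

\begin{proposition}\label{P:M}
Let $H=k^2+6z^2$ and $\varrho=z/H^2$. A solution of \eqref{res} yields, in each sector, a solution of
\begin{equation}\label{master}
\mathcal P_\nu\psi:=z^{-\nu}(z^\nu f\psi')'-\lambda(2\psi'+\nu\psi/z)-(k^2+V)\psi=S,
\end{equation}
as follows.
\begin{enumerate}
\item[(i)] For $\nu=5$: $\psi=z^{-4}\varphi$, $V=16z^2$, $S=-F_0/z$. Here $p=z\psi'+4\psi$.
\item[(ii)] For $\nu=3$: $\psi=y$, $V=0$, $S=-ik(F_0+3F_1/z)$. Here $ikp=\psi'$.
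\item[(iii)] For $\nu=1$: $\psi=\Psi/H$, where $\Psi=6m-Hz^{-2}\varphi$, and
\[
V=-\frac{8k^2z^2}H-\frac Hz\Big(\frac{12z^2f}{H^2}\Big)',\qquad S=\frac Hz\big(\varrho\,(2k^2F_2+HzF_1)\big)'.
\]
Here $q^0=\Psi(0)/2$ and
\begin{equation}\label{recon}
y(z)=-ikH(z)\int_0^1\frac{\tau\Psi'(\tau z)}{H(\tau z)^2}\,d\tau,\qquad Hzp=2iky-\Psi' .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) is a rewriting of \eqref{E0}.

For (ii), equations \eqref{rad}--\eqref{cons} give the first integral $ik(fp-z^{-3}E+F_1)=\lambda y$. Use it to eliminate $E$ from \eqref{E0}.

For (iii), let $\Xi=m-(\lambda-\frac13k^2z)y/(ik)$. There are two first integrals:
\begin{gather}
fp-z^{-3}E+\Xi-\tfrac13k^2z^{-2}\varphi+F_1=0,\label{C1}\\
(3\lambda+k^2z)m-ikfy-\tfrac23ikHz^{-2}b+k^2F_2=0.\label{C0}
\end{gather}
Both hold at $z=0$ by \eqref{cons}. By \eqref{rad}, the derivative of the left side of \eqref{C1} is the left side of \eqref{E0}. The derivative of the left side of \eqref{C0} is $k^2$ times the left side of \eqref{C1}.

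From \eqref{rad} we get $\Psi'=2iky-Hzp$, and hence $(z^2y/H)'=-ik\varrho\Psi'$. This proves \eqref{recon}. From \eqref{C0},
\[
\lambda\Psi=-Hz^{-2}E+2(ikfy-k^2zm-k^2F_2).
\]
Inserting this in \eqref{C1} gives
\[
Hz\,\Xi=f\Psi'-(\lambda+\tfrac13k^2z)\Psi-2k^2F_2-HzF_1 .
\]
On the other hand, $\Xi'=-\frac13k^2z^{-3}\varphi-(\lambda-\frac13k^2z)p$, so that
\[
(\varrho Hz\,\Xi)'=\varrho\,(Hz\,\Xi'+2k^2\Xi)=\varrho\big(\tfrac13k^2\Psi+(\lambda-\tfrac13k^2z)\Psi'\big).
\]
Combining the last two formulas,
\begin{equation}\label{Psi}
(\varrho f\Psi')'-\lambda(\varrho'\Psi+2\varrho\Psi')-\varrho\,\mathsf Q\Psi=\big(\varrho(2k^2F_2+HzF_1)\big)',\qquad \mathsf Q=\frac{k^2(k^2-2z^2)}{H}.
\end{equation}
The substitution $\Psi=H\psi$ gives \eqref{master}.
\end{proof}

On $\T$ the nonzero values of $k$ are bounded below. Hence $V$ is holomorphic and bounded, uniformly in $k$, on a fixed neighborhood of $[0,1]$. It is real on $[0,1]$.

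The next argument is that of Horowitz and Hubeny \cite{HH}.

\begin{lemma}\label{L:mode}
If $\re\lambda\ge0$, $\psi$ is holomorphic near $[0,1]$, and $\mathcal P_\nu\psi=0$, then $\psi=0$.
\end{lemma}

\begin{proof}
All three equations have the form \eqref{Psi} with zero right side. For $\nu=3,5$ we take $\Psi=\psi$, $\varrho=z^\nu$ and $\mathsf Q=k^2+V$. Suppose that $\Psi\ne0$. Then
\[
\mathcal E:=\int_0^1\varrho\,(f|\Psi'|^2+\mathsf Q|\Psi|^2)\,dz>0 .
\]
For $\nu=3,5$ this is clear. For $\nu=1$ it follows by writing $\Psi$ as a multiple of $\Psi_0=1+k^2z^2/4$ and integrating by parts, since
\[
\varrho\,\mathsf Q\Psi_0-(\varrho f\Psi_0')'=k^2z^3H^{-3}\big(4+\tfrac14k^4+\tfrac52k^2z^2+6z^4\big)>0 .
\]
Multiplying the equation by $\bar\Psi$ and integrating gives
\[
\lambda\Big(\varrho(1)|\Psi(1)|^2+2i\im\int_0^1\varrho\Psi'\bar\Psi\Big)=-\mathcal E .
\]
Thus $\lambda\neq0$ and $\varrho(1)|\Psi(1)|^2=-\mathcal E\re\lambda/|\lambda|^2\le0$. So $\Psi$ vanishes at $z=1$ to some order $n\ge1$. The indicial equation there gives $\lambda=-2n$, a contradiction.
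\end{proof}

\section{Linear estimates}\label{S4}

\subsection{Preliminaries}

Let $\ep>0$ be small, and put $\alpha=\ep^4$, $\gamma=\ep^{7/10}$, $\kk=1+k$. Constants $c,C$ are independent of $\ep$, $\xi$ and $\lambda$. We write
\[
X\lesssim Y\quad\text{if}\quad X\le C\ep^{-n}Y\ \text{ for some fixed }C,n .
\]
So powers of $\ep$ are ignored, but powers of $k$ are not. Define
\begin{gather*}
\Omega=\{-\alpha<\re z<1+\alpha,\ |\im z|<\alpha(1+\re z)\},\\
d(z)=\dist(z,\partial\Omega),\qquad D(z)=\dist(z,[0,1]),\qquad \ell(z)=\ep\re z+\ep^{-2}D(z).
\end{gather*}
The set $\Omega$ is convex. We have $d\ge\alpha/2$ on $[0,1]$ and $D\le3\alpha$ on $\Omega$. The function $\ell$ is convex, vanishes at $0$, and satisfies $\ep|z|\le\ell\le2\ep$ on $\Omega$. Thus, for $0\le\tau\le1$,
\begin{equation}\label{ray}
\ell(\tau z)\le\ell(z)-\ep(1-\tau)|z|,\qquad d(\tau z)\ge\tau d(z)+(1-\tau)\alpha/2 .
\end{equation}

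Let $z_\tau$ be the flow of the vector field $f/2$, with $z_0=z$. On $\partial\Omega$ this field has inward normal component at least $c\alpha$. Indeed, on the upper side, with $x=\re z$,
\[
\alpha\re f-\im f=\alpha(1+4x^3+3x^4)+O(\alpha^3),
\]
and the vertical sides are immediate. Hence the flow preserves $\Omega$, and
\begin{equation}\label{flow}
d(z_\tau)\ge c\min(d(z)+\alpha\tau,\alpha),\qquad
\Big|\frac{\partial z_\tau}{\partial z}\Big|=\Big|\frac{f(z_\tau)}{f(z)}\Big|\le Ce^{-\tau},\qquad
\frac{d}{d\tau}D(z_\tau)\le C\alpha^4 .
\end{equation}
The second bound holds because $f'/2=-2z^3$ and $\re z_\tau\ge0.9$ after a bounded time. For the third, note that $D$ can increase only where $|z|\le C\alpha$, and there $f=1+O(\alpha^4)$.

For functions holomorphic in $\Omega$, put $\mu_k=\kk+(\kk/d)^{1/2}$ and
\[
\|F\|_{Z_k}=\sup_\Omega e^{-k\ell}|F|,\qquad
\|F\|_{Y_k}=\sup_\Omega e^{-k\ell}\mu_k^{-1}|F|,\qquad
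\|F\|_{X_k}=\|F\|_{Z_k}+\|F'\|_{Y_k}.
\]
Elements of $Z_k$ are required to be continuous on $\bar\Omega$. Elements of $X_k$ are H\"older continuous there. Clearly $\|F\|_{Y_k}\le\kk^{-1}\|F\|_{Z_k}$. The norm of $U=(q,p)$ is $|q|$ plus the norm of $p$.

\begin{lemma}\label{L:calc}
The following operators have norm $\lesssim1$.
\begin{enumerate}
\item[(i)] $(\Theta+s)^{-1}$ on $Z_k$, $Y_k$ and $X_k$, for fixed $s>0$.
\item[(ii)] $z(\Theta+s)^{-1}:Y_k\to X_k$, for fixed $s\ge1$. The case $s=1$ is $\int_0^z$.
\item[(iii)] On functions vanishing at $0$: $z^{-1}:X_k\to Y_k$ and $\kk^{-1}z^{-1}:Z_k\to Z_k$.
\end{enumerate}
Moreover, if $\Lambda=\ep^{-3}\kk$, $|\beta|\le\kk$, and $\partial_tp+\Lambda p=\frac12fp'+F$, then
\begin{equation}\label{transport}
\sup_te^{\beta t}\|p\|_{X_k}\lesssim\|p(0)\|_{X_k}+\sup_te^{\beta t}\|F\|_{Y_k}.
\end{equation}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{ray}. For (ii), \eqref{ray} reduces the $Z_k$ bound to
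\[
|z|\int_0^1e^{-\ep k|z|\tau}\big(\kk+\kk^{1/2}(\alpha\tau)^{-1/2}\big)d\tau\lesssim1 .
\]
The derivative of $z(\Theta+s)^{-1}F$ is $F-(s-1)(\Theta+s)^{-1}F$, which is covered by (i). For (iii), use $F/z=(\Theta+1)^{-1}F'$ for the first bound. For the second, use the maximum principle on the disc $|z|\le\ep^4/(4\kk)$.

For \eqref{transport}, write
\[
p(t,z)=e^{-\Lambda t}p(0,z_t)+\int_0^te^{-\Lambda\tau}F(t-\tau,z_\tau)\,d\tau .
\]
We have $e^{(\beta-\Lambda)\tau}e^{k\ell(z_\tau)}\le e^{-\kk\tau}e^{k\ell(z)}$. Cauchy's estimate on discs of radius $\frac12\min(d,\ep^2/\kk)$ gives
\[
|F'|\lesssim e^{k\ell}\big(\kk^2+\kk^{1/2}d^{-3/2}\big)\|F\|_{Y_k}.
\]
By \eqref{flow}, $\mu_k(z_\tau)\le C\mu_k(z)$, and
\[
\int_0^\infty e^{-\kk\tau}\mu_k(z_\tau)\,d\tau\lesssim1,\qquad
\int_0^\infty e^{-\kk\tau}\big(\kk^2+\kk^{1/2}d(z_\tau)^{-3/2}\big)d\tau\lesssim\mu_k(z).
\]
These estimates bound $p$ and $p'$.
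\end{proof}

\subsection{Estimates on the real interval}

In this subsection $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2((0,1),z^\nu dz)$, and $\rho=\re\lambda$. Part (i) of the next lemma is the step that fails for spherical horizons.

\begin{lemma}\label{L:real}
There are $c_1,k_1>0$ such that the following holds for $\psi$ smooth on $[0,1]$ and $S=\mathcal P_\nu\psi$.
\begin{enumerate}
\item[(i)] If $|\rho|\le c_1\kk^{-2}$, then $\|\psi\|\le C\kk^2\|S\|$.
\item[(ii)] If $k\ge k_1$, $\rho>0$, and $\chi$ is Lipschitz with $\rho/4\le\chi'\le\rho$, then
\[
k\|e^{-\chi}\psi\|\le2\rho^{-1}\|e^{-\chi}S\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use a multiplier of Rellich--Morawetz type. Put $\psi=e^{\lambda z}u$ and $\tilde S=e^{-\lambda z}S$. Then
\begin{equation}\label{KS}
z^{-\nu}(z^\nu u')'-z^{-\nu}(\partial_z+\lambda)\big(z^{\nu+4}(\partial_z+\lambda)u\big)-(\lambda^2+k^2+V)u=\tilde S .
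\end{equation}
First let $\lambda=i\omega$ with $\omega$ real, and put $w=u'+i\omega u$. For smooth $\phi$,
\[
\langle\tilde S,\phi\rangle=-i\omega u(1)\bar\phi(1)-\langle u',\phi'\rangle+\langle z^4w,\phi'+i\omega\phi\rangle+\langle(\omega^2-k^2-V)u,\phi\rangle .
\]
The imaginary and real parts with $\phi=u$ give
\begin{equation}\label{lag}
\omega^2|u(1)|^2\le|\omega|\,\|\tilde S\|\|u\|,\qquad
\omega^2\|u\|^2\le\|u'\|^2+C\kk^2\|u\|^2+\|\tilde S\|\|u\| .
\end{equation}
The real part with $\phi=zu'+\frac{\nu+1}2u$ gives
\begin{multline*}
\|u'\|^2-\re\langle z^4w,u'\rangle+2\|z^2w\|^2+\tfrac12(k^2+V(1))|u(1)|^2\\
=\omega^2|u(1)|^2+\tfrac12\langle zV'u,u\rangle-\re\langle\tilde S,\phi\rangle .
\end{multline*}
The first three terms control $\|u'\|^2+\omega^2\|z^2u\|^2$. The real part with $\phi=z^4u$ then controls $k^2\|z^2u\|^2$ as well. For $\mathcal E=\|u'\|^2+(1+k^2+\omega^2)\|z^2u\|^2$ we obtain
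\begin{equation}\label{Mor}
\mathcal E\le C\|\tilde S\|\big(\|u'\|+(1+|\omega|)\|u\|\big)+C\big(\|u\|^2+|u(1)|^2\big).
\end{equation}

By compactness of the embedding and of the trace, for every $\delta'>0$,
\[
\|u\|^2+|u(1)|^2\le\delta'\|u'\|^2+C_{\delta'}\|z^2u\|^2 .
\]
So the last term of \eqref{Mor} is absorbed when $k^2+\omega^2$ is large. Then \eqref{lag} gives $\mathcal E^{1/2}\le C\kk\|\tilde S\|$ and
\begin{equation}\label{Mor2}
\|u'\|+(1+|\omega|)\|u\|\le C\kk^2\|\tilde S\| .
\end{equation}

Suppose that \eqref{Mor2} failed for bounded $(k,\omega)$. Then \eqref{Mor} and compactness would produce a nonzero solution of \eqref{KS} with $\tilde S=0$ and $\|u'\|<\infty$. The singular Frobenius solutions behave like $z^{1-\nu}$ or $\log z$ at $0$, and like $(1-z)^{-i\omega/2}$ or $\log(1-z)$ at $1$. None has $\|u'\|<\infty$. So $u$ would be holomorphic near $[0,1]$, contrary to Lemma \ref{L:mode}. Hence \eqref{Mor2} holds for all $k$ and $\omega$.

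Finally, replacing $i\omega$ by $\rho+i\omega$ changes the left side of \eqref{KS} by at most $C|\rho|(|u'|+(1+|\omega|)|u|)$. For small $c_1$ this is absorbed in \eqref{Mor2}.

(ii) Multiply \eqref{master} by $-\bar\lambda\bar\psi e^{-2\chi}z^\nu$, integrate, and take real parts. Dropping a nonnegative boundary term at $z=1$, we get
\begin{multline*}
\int_0^1\Big(\rho f|\psi'|^2-2\chi'f\re(\psi'\overline{\lambda\psi})+2\chi'|\lambda\psi|^2+\rho(k^2+V)|\psi|^2\Big)e^{-2\chi}z^\nu dz\\
\le\int_0^1|S||\lambda\psi|e^{-2\chi}z^\nu dz .
\end{multline*}
The first three terms in the bracket add up to at least $\frac14\rho|\lambda\psi|^2$. Also $|S||\lambda\psi|\le\frac14\rho|\lambda\psi|^2+\rho^{-1}|S|^2$, and $k^2+V\ge k^2/2$ for large $k$. This proves (ii).
\end{proof}

\subsection{Estimates in the complex domain}

Put $\varpi=1+\kk|z|$.

\begin{lemma}\label{L:complex}
Let $\re\lambda=2\ep k-\gamma$ and $s\in\{-1,0,1\}$. Let $\psi$ be holomorphic in $\Omega$, with $\psi$ and $\psi'$ bounded. If
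\[
|z|^{\nu/2}|\mathcal P_\nu\psi|\le\kk^{-\nu/2}\varpi^{s+\nu/2}e^{k\ell}\quad\text{on }\Omega,
\]
then $\kk|\psi|+|\psi'|\lesssim\kk^{-1}\varpi^se^{k\ell}$ on $\Omega$.
\end{lemma}

\begin{proof}
Let $A$ be a large constant, chosen below independently of $\ep$. Put
\[
\kappa=\ep^{-2}k+8A/\alpha,\qquad r=A/\kappa,\qquad
W=\kk^{-\nu/2}(16+\ep k|z|)^{s+\nu/2}e^{\ep k\re z+\kappa D}.
\]
Then $r\le\alpha/8$, and $\kappa$ and $1/r$ are comparable to $\kk$ up to powers of $\ep$. In the same sense, $W$ is comparable to $\kk^{-\nu/2}\varpi^{s+\nu/2}e^{k\ell}$. The gradient of the logarithm of $(16+\ep k|z|)^{s+\nu/2}$ is at most $\ep k/4$.

The function $\Phi=z^{\nu/2}\psi$, continued along any path that avoids $0$, satisfies
\begin{equation}\label{Liou}
(f\Phi')'-2\lambda\Phi'=\mathcal U\Phi+\Sigma,\qquad|\mathcal U|\le k^2+C|z|^{-2},\qquad|\Sigma|\lesssim W .
\end{equation}
Define
\[
\fn=\sup_{z\in\Omega,\ |z|\ge r}\frac{\kappa|\Phi|+|\Phi'|}W,
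\]
and let $\fn_0$ be the same supremum restricted to $D\le r$. By the maximum principle on $|z|\le r$, it suffices to prove $\fn\lesssim\kk^{-1}$.

\emph{Step 1: the real interval.} For $x\in[0,1]$, let $I_x=[x+r,x+2r]$ if $x\le1/2$, and $I_x=[x-2r,x-r]$ otherwise. We claim that
\begin{equation}\label{loc}
\int_{I_x}|\Phi|^2W^{-2}dz\lesssim\kk^{-5}.
\end{equation}
If $k<2\gamma/\ep=2\ep^{-3/10}$, then $\kk\lesssim1$ and $|\re\lambda|\le3\gamma\le c_1\kk^{-2}$ for small $\ep$. So Lemma \ref{L:real}(i) gives \eqref{loc}.

Otherwise $k\ge k_1$ and $\frac32\ep k\le\re\lambda\le2\ep k$. We apply Lemma \ref{L:real}(ii) with
\[
\chi=\log W+\tfrac14\ep k|z-x|,
\]
whose derivative lies between $\frac12\ep k$ and $\frac32\ep k$. Since $\|e^{-\chi}\mathcal P_\nu\psi\|^2\lesssim k^{-1}$, we obtain \eqref{loc} again.

\emph{Step 2: the zone $D\le r$.} By Montel's theorem and the identity theorem, for every $\delta'>0$,
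\[
\sup_{|z-x|\le2r}|\psi|\le\delta'\sup_{|z-x|<4r}|\psi|+C_{\delta'}\Big(r^{-1}\int_{I_x}|\psi|^2\Big)^{1/2}.
\]
The constant is independent of $x$ and $r$, by scaling. On the larger disc, $W$ varies by a factor depending only on $A$. Moreover, $|z|$ is comparable to $x+r$ there, except on $|z|<r$, where we use the maximum principle. Cauchy's estimate for $\psi'$ and \eqref{loc} therefore give
\begin{equation}\label{near}
\fn_0\le C_A\delta'\,\fn+C_{A,\delta'}\,\ep^{-n}\kk^{-1}.
\end{equation}

\emph{Step 3: the zone $D>r$.} In this step $C$ does not depend on $A$. Let $\fn_1$ be the supremum of $|\Phi'|/W$ in this zone. Move from $z$ towards the nearest point of $[0,1]$ until $D=r$. Along this segment $\log W$ decreases at rate at least $\kappa/2$. Integrating $\Phi'$ gives
\begin{equation}\label{vert}
\kappa|\Phi(z)|/W(z)\le\fn_0+2\fn_1 .
\end{equation}

Next follow the flow $z_\tau$ until it reaches $D=r$, which it does because $z_\tau\to1$. By \eqref{Liou},
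\[
\frac d{d\tau}\big[e^{-\lambda\tau}(f\Phi')(z_\tau)\big]=\tfrac12e^{-\lambda\tau}f(z_\tau)\,(\mathcal U\Phi+\Sigma)(z_\tau).
\]
Since $|f/2|\le0.6$ on $\Omega$, \eqref{flow} gives
\[
\frac d{d\tau}\log W(z_\tau)\le\tfrac34\ep k+C\kappa\alpha^4 .
\]
For small $\ep$ it follows that
\[
\Big|e^{-\lambda\tau}\frac{f(z_\tau)}{f(z)}\Big|\frac{W(z_\tau)}{W(z)}\le Ce^{-(1+\ep k)\tau/2}.
\]
Along the path $|z_\tau|\ge r$, and $\re z_\tau$ increases at rate at least $0.4$ while $|z_\tau|\le1/2$. Hence $\int e^{-\tau/2}|z_\tau|^{-2}d\tau\le C/r$. Using $|\Phi|\le\fn W/\kappa$, we find
\[
\fn_1\le C\fn_0+C\Big(\frac{k^2}{\kappa(1+\ep k)}+\frac1{\kappa r}\Big)\fn+\frac{C_A\ep^{-n}}{1+\ep k}
\le C\fn_0+C\big(\ep+A^{-1}\big)\fn+\frac{C_A\ep^{-n-1}}{\kk}.
\]
Combine this with \eqref{vert} and \eqref{near}. Choosing first $A$ large, then $\delta'$ small, and then $\ep$ small, we absorb $\fn$ and obtain $\fn\lesssim\kk^{-1}$.
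\end{proof}

\subsection{Main estimates}

\begin{proposition}\label{P:semi}
For small $\ep$ and every frequency $\xi$ of $\T$, the operator $\bL_\xi$ generates an analytic semigroup in the norm of $Z_k$, and
\[
\|e^{t\bL_\xi}\|\lesssim e^{(2\ep k-\gamma)t}.
\]
For $\xi=0$ this refers to the subspace $q=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: large $\lambda$.} Write $\bL_\xi U=(0,\frac12fp')+\bK U$. We claim that
\begin{equation}\label{K}
\|\bK U\|_{Z_k}\lesssim\kk\|U\|_{Z_k}.
\end{equation}
Let $\|U\|_{Z_k}=1$. By Lemma \ref{L:calc}(ii), $y$ and $kz^{-3}\varphi$ have norm $\lesssim1$. So $z^{-5}\cR$ has norm $\lesssim\kk$, and then $z^{-4}M$ has norm $\lesssim1$. Since $z^{-4}M+\frac14fp$ vanishes at $0$, \eqref{Lp} and Lemma \ref{L:calc}(iii) give \eqref{K}.

The flow $z_\tau$ acts on $Z_k$ as a strongly continuous semigroup with generator $\frac12f\partial_z$. By Montel's theorem it is compact for $\tau>0$. Hence $\bL_\xi$ generates a semigroup and has compact resolvent.

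For $|\vartheta|\le c\alpha$, the field $e^{i\vartheta}f/2$ still points into $\Omega$. Call its flow $z^\vartheta_\tau$. If $\re(\lambda e^{i\vartheta})\ge\ep^{-3}\kk$, then
\[
(\lambda-\tfrac12f\partial_z)^{-1}F=e^{i\vartheta}\int_0^\infty e^{-\lambda e^{i\vartheta}\tau}F(z_\tau^\vartheta)\,d\tau,
\]
and this operator has norm at most $2/\re(\lambda e^{i\vartheta})$. Take $\vartheta=\pm c\alpha$, use \eqref{K}, and sum a Neumann series. For some fixed $n_1$ we obtain
\begin{equation}\label{sector}
\|(\lambda-\bL_\xi)^{-1}\|\lesssim|\lambda|^{-1}\qquad\text{if }\ |\lambda|\ge\ep^{-n_1}\kk,\quad|\arg\lambda|\le\tfrac\pi2+\tfrac12c\alpha .
\end{equation}
In particular the semigroup is analytic.

\emph{Step 2: the spectrum.} The spectrum consists of eigenvalues. By Proposition \ref{P:M}, an eigenfunction gives a nonzero solution of $\mathcal P_\nu\psi=0$ in some sector. Lemma \ref{L:mode} excludes $\re\lambda\ge0$. If $2\ep k-\gamma\le\re\lambda<0$, then $k<\gamma/\ep$, and Lemma \ref{L:real}(i) applies. So there is no spectrum in $\re\lambda\ge2\ep k-\gamma$.

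\emph{Step 3: the resolvent bound.} Let $\re\lambda=2\ep k-\gamma$ and $|\lambda|\lesssim\kk$. We show that
\begin{equation}\label{resb}
\|(\lambda-\bL_\xi)^{-1}\|\lesssim\kk^{-1}.
\end{equation}
Take a right side $(\mathsf q,F)$ of norm one. If $\xi\ne0$, choose $U_1=(q_1,p_1)$, with $p_1$ independent of $z$, such that
\[
q_1^0=0,\qquad q_1^l=-i\xi_l\mathsf q^0/k^2,\qquad i\xi_{l'}(p_1)_{ll'}=\mathsf q^l-\lambda q_1^l .
\]
This is possible with $\|U_1\|_{Z_k}\lesssim\kk^{-1}$. The vector $(\lambda-\bL_\xi)U_1$ has first component $\mathsf q$ and norm $\lesssim1$. Subtracting $U_1$, we may therefore assume \eqref{res} with $\|F\|_{Z_k}\lesssim1$. Then
\[
|F_l|\lesssim|z|^le^{k\ell},\qquad l=0,1,2 .
\]
We now apply Lemma \ref{L:complex} in each sector.

For $\nu=5$ we have $|S|\lesssim e^{k\ell}/|z|$. Taking $s=-1$ gives $\kk|\psi|+|\psi'|\lesssim\varpi^{-1}e^{k\ell}$. Hence $|p|\lesssim\kk^{-1}e^{k\ell}$.

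For $\nu=3$ we have $|S|\lesssim\kk e^{k\ell}$. Taking $s=0$ gives $|y|+|p|\lesssim\kk^{-1}e^{k\ell}$.

For $\nu=1$, $|H|$ is comparable to $\kk^2$, and $|S|\lesssim|z|e^{k\ell}\le\kk^{-1}\varpi e^{k\ell}$. Taking $s=1$ gives
\[
\kk|\Psi|+|\Psi'|\lesssim\varpi e^{k\ell}.
\]
By \eqref{ray}, $\int_0^1e^{k\ell(\tau z)}d\tau\lesssim\varpi^{-1}e^{k\ell(z)}$. So \eqref{recon} gives first $|y|\lesssim\kk^{-1}e^{k\ell}$, and then $|zp|\lesssim\kk^{-2}\varpi e^{k\ell}$. The maximum principle near $z=0$ yields $|p|\lesssim\kk^{-1}e^{k\ell}$.

The components of $q$ are $-y(0)$ and $\Psi(0)/2$, so \eqref{resb} follows.

\emph{Step 4: the semigroup.} We write $e^{t\bL_\xi}$ as the usual contour integral of the resolvent \cite[Section II.4]{EN}. The contour consists of the segment
\[
\re\lambda=2\ep k-\gamma,\qquad|\im\lambda|\le\ep^{-n_1-5}\kk,
\]
and of two rays leaving its ends in the directions $\pm(\frac\pi2+\frac14c\alpha)$. By \eqref{resb} and \eqref{sector},
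\[
\|e^{t\bL_\xi}\|\lesssim e^{(2\ep k-\gamma)t}\Big(1+\int_0^\infty\frac{e^{-c\alpha\tau t/8}}{\kk+\tau}\,d\tau\Big).
\]
This proves the claim for $t\ge\ep^{n_2}/\kk$, for any fixed $n_2$. For shorter times it follows from \eqref{K} and Gronwall's inequality, if $n_2$ is large.
\end{proof}

\begin{proposition}\label{P:lin}
Let $\partial_tU=\bL_\xi U+(0,F)$ and $\beta=\frac12\gamma-3\ep k$. Then, on any time interval starting at $0$,
\[
\sup_te^{\beta t}\|U\|_{X_k}\lesssim\|U(0)\|_{X_k}+\sup_te^{\beta t}\|F\|_{Y_k}.
\]
\end{proposition}

\begin{proof}
Call the right side $\mathsf A$. Let $p_1$ solve $\partial_tp_1+\Lambda p_1=\frac12fp_1'+F$ with zero data, and put $U_1=(0,p_1)$. By \eqref{transport}, $e^{\beta t}\|U_1\|_{X_k}\lesssim\mathsf A$. The difference $U_2=U-U_1$ solves
\[
\partial_tU_2=\bL_\xi U_2+(\bK+\Lambda)U_1 .
\]
By Duhamel's formula, Proposition \ref{P:semi} and \eqref{K},
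\[
e^{\beta t}\|U_2\|_{Z_k}\lesssim\mathsf A+\mathsf A\kk\int_0^te^{-(\gamma/2+\ep k)\tau}d\tau\lesssim\mathsf A .
\]
This construction also proves existence. Finally, $p$ solves the damped transport equation with source $F+\Lambda p+(\bK U)_p$. The $Y_k$ norm of this source is $\lesssim e^{-\beta t}\mathsf A$, so \eqref{transport} gives the result.
\end{proof}

\section{Global existence and decay}\label{S5}

In this section we combine Proposition \ref{P:lin} with an estimate for the nonlinearity and prove Theorem \ref{T1}.

\subsection{The nonlinear terms}

Fix a small $\ep\le R/8$ and a time interval $[0,t_*]$. Let $R(t)=R(0)-3\ep t$, and assume $R(t)\ge R/2$ on this interval. For $F=\sum_\xi F_\xi(t,z)e^{i\xi\cdot x}$, define
\[
\|F\|_\cX=\sum_\xi\sup_te^{R(t)k}\|F_\xi(t)\|_{X_k},\qquad
\|F\|_\cY=\sum_\xi\sup_te^{R(t)k}\|F_\xi(t)\|_{Y_k}.
\]
The coefficients are required to be continuous in $t$, locally uniformly in $z$. Functions independent of $z$, such as $q$, are included.

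The space $\cX$ is a Banach algebra and $\cY$ is a module over it, with constants depending only on $R$. Indeed, let $\xi=\xi'+\xi''$ and $\Delta=k'+k''-k\ge0$. Since $R(t)-\ell\ge R/4$,
\[
\mu_{k'}\,e^{(R(t)-\ell)k}\le(1+\Delta)e^{-R\Delta/4}\,\mu_k\,e^{(R(t)-\ell)(k'+k'')},
\]
and the same holds without the factors $\mu$. Also $\partial_i$ and $\partial_z$ map $\cX$ to $\cY$ with norm at most one, and parts (i)--(iii) of Lemma \ref{L:calc} carry over to these spaces.

\begin{lemma}\label{L:N}
There is a fixed $n$ such that $\mathcal F$ is a holomorphic map from the ball $\|U\|_\cX<\ep^n$ to $\cY$, with norm $\lesssim1$. The same holds, with values in $\cX$, for the map from $U$ to $B$. On a smaller ball of the same kind, $\mathcal N(U)=\mathcal F(U)-(\bL U)_p$ satisfies
\begin{equation}\label{Lip}
\|e^{\gamma t/2}(\mathcal N(U)-\mathcal N(U'))\|_\cY\lesssim(\|U\|_\cX+\|U'\|_\cX)\,\|e^{\gamma t/2}(U-U')\|_\cX .
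\end{equation}
\end{lemma}

\begin{proof}
We follow the hierarchy \eqref{R}. Each membership below is a holomorphic map of $U$ with norm $\lesssim1$, and $\partial$ denotes an $x$-derivative.

We have $z^{-4}\varphi=(\Theta+4)^{-1}p\in\cX$. By Lemma \ref{L:calc}(ii), also $z^{-3}\partial\varphi=z(\Theta+4)^{-1}\partial p\in\cX$. Expanding the exponential,
\[
h-I,\quad h^{-1}-I,\quad P,\quad z\partial h\ \in\ z^4\cX .
\]
In the same way, \eqref{R1} gives $N-1,\ z\partial N\in z^8\cX$.

The right side of \eqref{R2} is in $z^5\cY$. So $z^{-4}\zeta_i\in\frac12q^i+\int_0^z\cY\subset\cX$. Equation \eqref{R3} then gives $b,\ z\partial b\in z^4\cX$.

The tensor $\cR$ is linear in $z\partial(z\partial h)$ and $z\partial\zeta$, and its remaining terms are quadratic in $z\partial h$ and $\zeta$. Hence $\cR\in z^5\cY$. Equations \eqref{R4} and \eqref{R6} give $j-\frac12,\ a-\frac12\in z^4\cX$.

For $\tilde M=z^{-4}M$, equation \eqref{R5} says
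\[
(2\Theta+3)\tilde M+2[P,\tilde M]\in\cX+z\cY .
\]
Since $(2\Theta+3)^{-1}z=\frac12z(\Theta+\frac52)^{-1}$ and $P$ is small, a Neumann series gives $\tilde M\in\cX$. Thus $ap+v\in\cX$. By \eqref{cancel} and Lemma \ref{L:calc}(iii), $\mathcal F(U)\in\cY$. The statement about $B$ has been proved along the way.

The map $\mathcal N$ and its differential vanish at $0$. By Cauchy's estimates, $\|d\mathcal N(U)\|\lesssim\|U\|_\cX$ on a smaller ball. The differential commutes with multiplication by functions of $t$, which gives \eqref{Lip}.
\end{proof}

\subsection{The iteration}

The equations for $q$ are linear and conserve its mean, which is zero. Sum Proposition \ref{P:lin} over $\xi$ and use \eqref{Lip}. The contraction principle then gives the following statement, for some fixed $n$ and all small $\ep$. If
\[
\mathsf A:=\sum_\xi e^{R(0)k}\|U_\xi(0)\|_{X_k}\le\ep^{3n},
\]
then \eqref{red} has a solution on $[0,t_*]$ with
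\begin{equation}\label{step}
\|e^{\gamma t/2}U\|_\cX\le\ep^{-n}\mathsf A .
\end{equation}
It is unique in the ball used for the contraction, and so it is real for real data.

We apply this on the intervals $[t_l,t_{l+1}]$, with
\[
t_l=2^l-1,\qquad\ep_l=\ep_0\,2^{-15l/14},\qquad R_0=R,\qquad R_{l+1}=R_l-3\ep_l2^l-2\ep_l .
\]
Since $\sum_l\ep_l2^l\le C\ep_0$, we can fix $\ep_0$ so small that $R_l\ge R/2$ for all $l$. Let $\mathsf A_l$ be the norm of $U(t_l)$ formed with $\ep_l$ and $R_l$. By the hypothesis of Theorem \ref{T1}, $\mathsf A_0\le C\delta$.

In passing from $\ep_l$ to $\ep_{l+1}$, the domain $\Omega$ shrinks and $\mu_k$ increases. Because $0\le\ell\le2\ep$, the $X_k$ norm grows by at most the factor $e^{2\ep_lk}$. This is paid for by the last term in $R_{l+1}$. Since $\ep_l^{7/10}2^l=\ep_0^{7/10}2^{l/4}$, estimate \eqref{step} gives
\begin{equation}\label{rec}
\mathsf A_{l+1}\le\ep_l^{-n}\exp\big(-\tfrac12\ep_0^{7/10}2^{l/4}\big)\mathsf A_l,
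\end{equation}
provided $\mathsf A_l\le\ep_l^{3n}$. The product of the factors $\ep_{l'}^{-n}$ for $l'<l$ is at most $e^{Cl^2}$. Therefore, as long as the iteration continues,
\[
\mathsf A_l\le C\delta\exp(-c\,2^{l/4}).
\]
If $\delta_0$ is small, the right side is below $\ep_l^{3n}$ for every $l$. By induction, the solution exists for all $t\ge0$.

\subsection{Solution to the original system}

Let $t\in[t_l,t_{l+1}]$, so that $2^l\le1+t\le2^{l+1}$. By \eqref{step} and Lemma \ref{L:N}, the functions $U$ and $B-\bar B$ are holomorphic for $|\im x|<R/4$ and $z$ in the domain $\Omega$ belonging to $\ep_l$. There they are bounded by
\[
C\ep_l^{-n'}\mathsf A_l\le C\delta e^{-ct^{1/4}},
\]
for some fixed $n'$. Since $\ep_l^4=\ep_0^42^{-30l/7}$, we may decrease $c$ so that $z_*(t)\le1+\ep_l^4/2$.

Cauchy's estimates now bound derivatives in $x$ and $z$ on $\mathcal M$, at the cost of powers of $\ep_l$. Differentiating \eqref{red} and \eqref{R} shows that the solution is smooth in $t$, and bounds the time derivatives in the same way. Powers of $\ep_l$ are absorbed by the exponential, and \eqref{decay} follows. By Proposition \ref{P:E}, $G$ solves \eqref{E}.

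On $z=z_*(t)$ we have $f\le-4c(1+t)^{-5}$, while $a$ and $j$ differ from $f/2$ by $O(\delta e^{-ct^{1/4}})$. So $a<0$ and $j<0$ there if $\delta_0$ is small. The expansions of the tori along the future null normals $-n$ and $\bar n$ are $-3z$ and $3j/z$. Both are negative, so the tori are trapped. Finally, the squared length of $d(z-z_*(t))$ is $2z^2N^{-1}(a+dz_*/dt)<0$, so the inner boundary is spacelike. This proves Theorem \ref{T1}. \qed

\section{Comparison with the viscous fluid}\label{S6}

We now prove Theorem \ref{T2}. Let $U_{\rm lin}$ solve $\partial_tU=\bL U$ with data $(\mathfrak q(x/L),0)$. The difference $U-\delta U_{\rm lin}$ solves the linear equation with zero data and source $\mathcal N(U)$. Its norms at the times $t_l$ obey \eqref{rec} with $\mathsf A_l$ on the right replaced by the norm of the difference plus $\ep_l^{-n'}\mathsf A_l^2$. The argument of Section \ref{S5} therefore gives
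\[
\sup_{t\ge0}|U-\delta U_{\rm lin}|\le C(L)\delta^2 .
\]
This is at most $\delta/L$ for $\delta\le\delta(L)$. It remains to compare the two linear evolutions on finitely many modes, for which $k$ is comparable to $1/L$.

Fix $\ep$ independently of $L$. We have $\bL_0(q,p)=(0,\bL_0p)$, and by Proposition \ref{P:semi} the part acting on $p$ generates an exponentially decaying analytic semigroup. The proof for $\xi=0$ does not involve the torus. The operator $\bL_\xi-\bL_0$ is bounded, polynomial in $\xi$, and $O(k)$.

By analytic perturbation theory \cite[Chapter VII]{Ka}, for small $k$ there is a spectral projection of rank four, within $O(k)$ of the projection onto $q$. Its range is a graph $p=\mathcal W(\xi)q$ with $\mathcal W=O(k)$. The contour of Proposition \ref{P:semi} for $\xi=0$ remains in the resolvent set, so the complementary part of the semigroup decays uniformly.

To first order in $k$, the function $p=\mathcal Wq$ solves \eqref{E0} with $\lambda=0$, $F_0=0$, $y=-q$ and $b=-qz^4/4$. Thus $(fp)'=\frac14\mathsf c\,ikq$. Since $f(1)=0$,
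\[
fp=\tfrac14\mathsf c\,ikq\,(z-1),\qquad p|_{z=0}=-\sigma[q/4]+O(k^2),
\]
where $\sigma[u]=2\widehat{\partial u}$ is the linearized shear. This is the viscous stress with $\eta=1$.

On the graph, therefore, $\partial_tq=(\mathsf M+O(k^3))q$. The matrix $\mathsf M$ equals $-k^2/4$ on the transverse components, and on $(q^0,q^1)$ it equals
\[
\begin{pmatrix}0&-ik\\-ik/3&-k^2/3\end{pmatrix}.
\]
The eigenvalues of this block are $\pm ik/\sqrt3-k^2/6+O(k^3)$, and its eigenvectors are uniformly independent. Hence $\|e^{t\mathsf M}\|\le Ce^{-ck^2t}$. By Duhamel's formula, the $O(k^3)$ term changes the evolution by $O(k)$, uniformly in time. For data $(q_\xi(0),0)$ we conclude that
\begin{equation}\label{hyd}
|q_\xi(t)-e^{t\mathsf M}q_\xi(0)|+\big|p_\xi(t)|_{z=0}\big|\le Ck\,|q_\xi(0)|,\qquad t\ge0 .
\end{equation}

For the fluid,
\begin{gather*}
\dot{\mathcal T}^{00}=12\dot\theta+a_1(3\partial_t\dot\theta+\partial_i\dot u^i),\qquad
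\dot{\mathcal T}^{0i}=4\dot u^i+a_2(\partial_i\dot\theta+\partial_t\dot u^i),\\
\dot{\mathcal T}^{ij}=\tfrac13\dot{\mathcal T}^{00}\delta^{ij}-\sigma[\dot u]_{ij}.
\end{gather*}
Now let $q^\mu=\dot{\mathcal T}^{0\mu}$, and put $\pi^0=\dot\theta-q^0/12$ and $\pi^i=\dot u^i-q^i/4$. Then $q$ obeys the first line of \eqref{red}, with $-\sigma[q/4+\pi]$ in place of $p|_{z=0}$. Moreover $\pi(0)=0$, and
\[
\partial_t\pi^0=-\frac4{a_1}\pi^0-\frac13\partial_i\pi^i,\qquad
\partial_t\pi^i=-\frac4{a_2}\pi^i-\partial_i\pi^0-\frac14\partial_l\sigma[q/4+\pi]_{il}.
\]
The same perturbation argument applies to this finite-dimensional system. Its invariant graph is $\pi=O(k^2)q$, so it has the same matrix $\mathsf M$. Hence \eqref{hyd} holds for the fluid as well, with $-\sigma[\dot u]$ in place of $p|_{z=0}$. Subtracting the two estimates and summing over the modes of $\mathfrak q$ proves Theorem \ref{T2}. \qed

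\end{document}
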